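# Hypersurfaces with free boundary and constant mean curvature: concentration along the whole boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be a smooth bounded domain of $\mathbb R^{m+1}$, $m\ge2$, or a compact Riemannian manifold with boundary. Let $K$ be a component of $\partial\Omega$, with mean curvature $H_K$. For every $H>-\min H_K$ and every large integer $N$, we construct a smooth embedded hypersurface of constant mean curvature $H$ which has $N$ boundary components and meets $\partial\Omega$ perpendicularly, or at any prescribed angle. These hypersurfaces converge to $K$ as $N\to\infty$, and the bound on $H$ cannot be lowered. No symmetry, non-degeneracy or genericity is assumed. In particular, every strictly mean convex domain of dimension at least three contains infinitely many smooth embedded free boundary minimal hypersurfaces.

**AMS subject classification:** 53A10, 53C42, 35R35.

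## 1. Introduction

Let $\Omega$ be a smooth bounded domain of $\mathbb R^{m+1}$, $m\ge 2$, or the interior of a compact Riemannian $(m+1)$-manifold with boundary. The *partitioning problem* asks for the sets $E\subset\Omega$ which are critical for the relative perimeter among sets of the same volume. For a smooth interface $\Sigma=\overline{\partial E\cap\Omega}$, this is the case $\gamma=\pi/2$ of the system
$$
H_\Sigma\equiv H,\qquad \partial\Sigma\subset\partial\Omega,\qquad \Sigma\text{ meets }\partial\Omega\text{ at the angle }\gamma. \tag{1.1}
$$
Other values of $\gamma\in(0,\pi)$ describe capillary hypersurfaces. The angle is measured inside $E$. Mean curvature means the sum of the principal curvatures, with signs such that $H_\Sigma>0$ when $E$ is a ball and $H_{\partial\Omega}>0$ when $\Omega$ is a ball.

For general domains, control of the topology of solutions has mostly been limited to the simplest types. Discs were found by Struwe [22, 23] and Grüter–Jost [8], see also [21], and minimal annuli by Maximo–Nunes–Smith [19] and Ko–Shao [12]. When $3\le m+1\le7$, min-max theory gives infinitely many free boundary minimal hypersurfaces (Wang [25]) and free boundary hypersurfaces of prescribed mean curvature [24]. In dimension three it also gives capillary surfaces [14]. The topology of these solutions is not prescribed, and in higher dimensions the method allows singularities.

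Much more is known in the ball $B^3$. Fraser and Schoen [6] found there minimal surfaces of genus zero with arbitrarily many boundary components. Examples close to the sphere are studied in [7, 10], and every topological type is realized in [11]. These works rely on symmetry or on the Steklov eigenvalue problem, and neither is available in a general domain.

A different approach lets $\Sigma$ concentrate on a subset of $\partial\Omega$. Fall [3] obtained small half-spheres near points. Fall and Mahmoudi [4], following [18], obtained half-tubes around non-degenerate minimal submanifolds of $\partial\Omega$ of dimension $1\le k\le m-1$. There $H$ must be large and must avoid a set of resonant values.

We treat the remaining case $k=m$. The half-tube becomes a thin film along the wall, which has no boundary and in general does not have constant mean curvature. Both defects can be repaired by tying the film to the wall with many small catenoidal necks. The outcome requires neither non-degeneracy nor a gap condition, and $H$ need not be large.

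**Theorem 1.1.** *Let $K$ be a connected component of $\partial\Omega$, let $\gamma\in(0,\pi)$, and let $H\in\mathbb R$ satisfy*
$$
f:=H+H_K>0\quad\text{on }K. \tag{1.2}
$$
*Then, for every sufficiently large integer $N$, problem (1.1) has a smooth, compact, properly embedded solution $\Sigma_N$ diffeomorphic to $K$ with $N$ disjoint open balls removed. As $N\to\infty$, $\Sigma_N$ converges to $K$ in the Hausdorff distance and as a varifold of multiplicity one, and*
$$
\sin\gamma\;\mathcal H^{m-1}|_{\partial\Sigma_N}\rightharpoonup f\,\mathcal H^m|_K. \tag{1.3}
$$

The case $H=0$, $\gamma=\pi/2$ reads as follows.

**Corollary 1.2.** *If $\partial\Omega$ has a strictly mean convex component, then $\Omega$ contains infinitely many smooth, connected, properly embedded free boundary minimal hypersurfaces, with uniformly bounded area. In a strictly mean convex domain diffeomorphic to $B^3$, there are such surfaces of genus zero with any sufficiently large number of boundary components.*

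One may also prescribe the volume.

**Theorem 1.3.** *Assume (1.2). For every sufficiently small $V>0$ there is a set $E$ of volume $V$ whose interface is a hypersurface of the type described in Theorem 1.1, with a constant mean curvature $H_V$ that tends to $H$ as $V\to0$.*

**Remark 1.4.**

- Condition (1.2) holds in every domain once $H$ is large. Theorem 1.3, applied with several values of $H$, shows that in every domain the number of solutions of the partitioning problem with volume $V$ tends to infinity as $V\to0$.
- The inequality $f\ge0$ is necessary for this kind of concentration, see Proposition 2.1. We leave open the borderline case $\min f=0$.
- To our knowledge, Corollary 1.2 is new already for general convex bodies of $\mathbb R^3$ as regards the topology. For $m+1\ge8$ we know of no earlier result that gives even one smooth free boundary minimal hypersurface in every uniformly convex body.

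The construction is a one-sided version of *doubling*, for which see Butscher–Pacard [1] and Kapouleas–McGrath [9]. The closest earlier works are those of Kapouleas–Zou [10], who construct symmetric minimal surfaces close to the boundary of $B^3$, and of Chu–Stern [2], who double index one minimal surfaces in generic three-manifolds. The idea of placing the necks at extrema of a Coulomb-type energy comes from [2]. Maximizing a reduced energy over separated configurations is also familiar from spike solutions [16].

The difficulty is that the error in the total energy is far larger than the energy gained by moving one neck. We therefore compare only configurations which differ by a single neck. In Section 3 we replace each neck by a functional of the height of the film on a small sphere, and we cut off the nonlinear terms. In Section 4 we minimize over the height and maximize over the positions. This gives an *exchange inequality*. In Section 5 we deduce from it that the necks are separated and have almost the same size. The separation argument adapts one of Lieb for Coulomb gases, see [20]. In Section 6 we show that the cut-offs are inactive and that the contact angle is exactly $\gamma$.

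## 2. Preliminaries

### 2.1. First variation for capillary hypersurfaces

Let $D=\partial E\cap\partial\Omega$ be the wetted region, and set
$$
\mathcal E(\Sigma)=\operatorname{Area}(\Sigma)-H\operatorname{Vol}(E)-\cos\gamma\,\operatorname{Area}(D).
$$
Let $\nu$ be the outer normal of $E$, $n$ the outer conormal of $D$, and $\gamma_\Sigma$ the contact angle. Along a vector field $Y$ tangent to $\partial\Omega$, the first variation is
$$
\int_\Sigma(H_\Sigma-H)\langle Y,\nu\rangle+\int_{\partial\Sigma}(\cos\gamma_\Sigma-\cos\gamma)\langle Y,n\rangle. \tag{2.1}
$$

**Proposition 2.1.** *Let $\Sigma_j$ solve (1.1). Suppose that the sets $E_j$ lie in collars shrinking to $K$, that $\Sigma_j\to K$ as varifolds with multiplicity one, and that $\operatorname{Area}(K\setminus D_j)\to0$. Then (1.3) holds. In particular $f\ge0$.*

**Proof.** Let $t$ be the distance to $K$, and let $Y=\varphi\,\partial_t$ with $\varphi\in C^\infty(K)$. The divergence theorem on $\Sigma_j$ gives
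$$
\sin\gamma\int_{\partial\Sigma_j}\varphi=H\int_{\Sigma_j}\langle Y,\nu\rangle-\int_{\Sigma_j}\operatorname{div}_{\Sigma_j}Y .
$$
By the divergence theorem in $E_j$, the first integral on the right tends to $\int_K\varphi$. The second tends to $-\int_KH_K\varphi$. ∎

### 2.2. Fermi coordinates near $K$

Put $\omega=|S^{m-1}|$, and define $\varepsilon,\delta>0$ by
$$
N\varepsilon^m=\int_Kf,\qquad \omega\delta^{m-1}=\varepsilon .
$$
From now on all lengths are divided by $\varepsilon$. Then $K$ becomes a manifold $K_\varepsilon$ with $\int_{K_\varepsilon}f=N$, and $H$ is replaced by $\varepsilon H$ in $\mathcal E$. Near $K_\varepsilon$ the metric is $dt^2+g_t$. We fix a smooth extension of the original metric to negative $t$.

Apart from the constant $-\cos\gamma$, the energy density of a graph $t=u(x)$ is $F(x,u,\nabla u)$, where
$$
F(x,t,q)=J(x,t)\sqrt{1+|q|^2_{g_t}}-\varepsilon H\int_0^tJ(x,s)\,ds .
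$$
Here $J=1-\varepsilon H_Kt+O(\varepsilon^2)$ is the volume density of $g_t$ with respect to $g_0$. Therefore
$$
F=\sqrt{1+|q|^2}-\varepsilon f(x)\,t+a(x,t)+b(x,t,q). \tag{2.2}
$$
For bounded $(t,q)$ we have $a=O(\varepsilon^2)$ and $b=O(\varepsilon)$, with all derivatives. Both $b$ and $b_q$ vanish at $q=0$. In normal coordinates on a ball of bounded radius, $g_0$ is Euclidean up to $O(\varepsilon^2)$ and $f$ is constant up to $O(\varepsilon)$.

### 2.3. The catenoid

Take the catenoid of waist radius one around the $t$-axis of $\mathbb R^m\times\mathbb R$. Translate it vertically so that it meets $\{t=0\}$ at the angle $\gamma$, measured on the side away from the axis. Let $\mathcal C_*$ be its part in $\{t\ge0\}$. Its boundary, the *contact sphere*, has radius $(\sin\gamma)^{-1/(m-1)}$. Let $r_0$ be twice this radius.

For $r=|x|\ge r_0$, the hypersurface $\mathcal C_*$ is the graph of a function $h(r)>0$ with $h'=(r^{2m-2}-1)^{-1/2}$. Dilations produce the vertical variation
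$$
\zeta=h-rh'.
$$
It has a positive limit at infinity if $m\ge3$, and $\zeta\sim\log r$ if $m=2$.

**Lemma 2.2.** *Let $\varphi$ be a Jacobi field on $\mathcal C_*$ with $\nabla\varphi\in L^2$, and with $\varphi\in L^{2m/(m-2)}$ if $m\ge3$. Expand $\varphi$ in spherical harmonics. Suppose that the components of degree one vanish on the contact sphere, and that all the others satisfy the linearized contact angle condition. Then $\varphi=0$.*

**Proof.** The component of degree zero is a multiple of the dilation field, which the integrability assumptions exclude.

Horizontal translations give the positive solution $r^{1-m}$ in degree one, and it satisfies the linearized angle condition. Write a component of degree $j\ge1$ as $r^{1-m}y(s)$, where $s$ is arclength along the profile from the contact sphere. With $\lambda_j=j(j+m-2)$,
$$
(r^{1-m}y')'=(\lambda_j-\lambda_1)\,r^{-1-m}y .
$$
We have $y(0)=0$ if $j=1$, and $y'(0)=0$ if $j\ge2$. If $y\not\equiv0$, it follows that $|y'|\ge cr^{m-1}$ for large $s$. The component then grows at least like $r$, contrary to $\nabla\varphi\in L^2$. ∎

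### 2.4. Notations

We use a small constant $R$ and a large constant $\Lambda$, both fixed in Section 5. The constants $c,C$ depend only on $\Omega,H,\gamma$. The constants $C_R$ may also depend on $R$, but not on $\Lambda$. The symbols $o(\cdot)$, $O(\cdot)$, $\asymp$ refer to $N\to\infty$ with $R,\Lambda$ fixed, and are uniform in all points of $K_\varepsilon$. We always take $N$ large.

Let $\chi$ be a smooth cut-off function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $v\in H^1(K_\varepsilon)$, let $\bar v(x)$ be the mean of $v$ over $\partial B_R(x)$, computed in normal coordinates at $x$. The function $\bar v$ is continuous. Finally, set
$$
t_0=\delta\,h(R/\delta),\qquad \kappa=\frac{(m-1)\,\varepsilon}{\delta\,\zeta(R/\delta)} .
$$
Then $\kappa\asymp\delta^{m-2}$ if $m\ge3$, and $\kappa\asymp1/\log(1/\delta)$ if $m=2$. In all dimensions,
$$
\kappa\to0,\qquad t_0\asymp\varepsilon/\kappa\to0,\qquad \kappa\log(1/\varepsilon)\le C_R. \tag{2.3}
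$$

## 3. Geometry of films and necks

### 3.1. Perturbed films

For the graph of $u=t_0+\varepsilon v$, formula (2.2) gives
$$
\varepsilon^{-2}\big[F(x,t_0+\varepsilon v,\varepsilon\xi)-F(x,t_0,0)\big]=\tfrac12|\xi|^2-fv+r_1(x,v)+r_2(x,v,\xi),
$$
where $r_1$ is the contribution of $a$. We use the truncated Lagrangian
$$
L=\tfrac12|\xi|^2-fv+\mathcal R,\qquad \mathcal R=\chi(\varepsilon v)\big[r_1+\chi(\kappa|\xi|^2)\,r_2\big].
$$
On the support of the cut-offs, $r_2=O(\varepsilon|\xi|^2)$ by (2.3). Differentiating, we find
$$
\begin{gathered}
|\mathcal R|\le C,\qquad |\mathcal R_v|\le C\varepsilon,\qquad |\mathcal R_\xi|\le C\varepsilon\kappa^{-1/2},\\
|\mathcal R_{vv}|\le C\varepsilon^2,\qquad |\mathcal R_{v\xi}|\le C\varepsilon^{3/2},\qquad |\mathcal R_{\xi\xi}|\le C\varepsilon .
\end{gathered}\tag{3.1}
$$

### 3.2. Perturbed necks

Fix $p\in K_\varepsilon$ and normal coordinates at $p$. Everything below is invariant under rotations of these coordinates. Let
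$$
\mathcal C=\delta\mathcal C_*\cap\{|x|\le R\}.
$$
Its rim $\{|x|=R\}$ lies at height $t_0$. We call $\mathcal C\cap\{|x|\le r_0\delta\}$ the *core*. The rest is the graph of $t_0+\varepsilon v_0$ over the annulus $A=\{r_0\delta\le|x|\le R\}$, and we identify it with $A$. The formula for $h'$ gives
$$
|\nabla v_0|\le C|x|^{1-m},\qquad \int_A|v_0|\le CR^2,\qquad \int_A|\nabla v_0|^2\le C_R/\kappa. \tag{3.2}
$$

Choose on $\mathcal C_*$ a smooth rotationally invariant vector field $Z$ with $\langle Z,\nu\rangle>0$. We take $Z=-x/|x|$ near the contact sphere and $Z=\partial_t$ on a neighborhood of $\{|x|\ge r_0\}$, and we transfer $Z$ to $\mathcal C$. A function $w$ on $\mathcal C$ defines the perturbed neck $\{X+\varepsilon w(X)Z(X):X\in\mathcal C\}$. Put
$$
\mu=\delta^{m-1}|x|^{-m},\qquad z=\varepsilon(\mu w,\nabla w),\qquad \|w\|^2=\int_{\mathcal C}|\nabla w|^2+\mu^2w^2 .
$$
The quantity $z$ is the scale invariant size of the perturbation. Integrating spherical means outward from the core, and using the Poincaré inequality on spheres, we get
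$$
\kappa\int_{\mathcal C}w^2\le C_R\|w\|^2. \tag{3.3}
$$

Let $\mathcal W\subset H^1(\mathcal C)$ consist of the functions whose trace on the contact sphere is orthogonal to $x^1,\dots,x^m$. This constraint centers the neck at $p$. Let $\mathcal W_0\subset\mathcal W$ consist of the functions which also vanish on the rim. We write $\bar w$ for the mean of $w$ on the rim. For $\psi\in H^{1/2}(\partial B_R)$, with mean $\bar\psi$ and Euclidean harmonic extension $\hat\psi$, set
$$
\|\psi\|^2=\langle\psi,\psi\rangle:=\kappa\bar\psi^2+\int_{B_R}|\nabla\hat\psi|^2 .
$$

Write $\varepsilon^{-2}$ times the energy of the perturbed neck as $\int_{\mathcal C}\mathcal L^{\rm ex}(X,w,\nabla w)$. Here the volume and the wetted area are expressed as integrals over the neck of $m$-forms proportional to the volume form of $K_\varepsilon$. Let $\mathcal L^0$ be the same density for the Euclidean metric and $H=0$. Let $\mathcal L^2$ be its Taylor polynomial of degree two in $(w,\nabla w)$. The catenoid is stationary and its flux is $\omega\delta^{m-1}=\varepsilon$. Hence
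$$
\int_{\mathcal C}\mathcal L^2=\text{const}+\bar w+\tfrac12Q(w,w).
$$
The form $Q$ is uniformly bounded for $\|\cdot\|$, and its principal part is uniformly elliptic. On $A$ it has no lower order terms, and its coefficients are Euclidean up to $O(|x|^2\mu^2)$. Its Euler–Lagrange equations are the Jacobi equation and the linearized angle condition for $w\langle Z,\nu\rangle$.

For small $|z|$ and $|\varepsilon w|\le2$, the function $\varepsilon^2\mathcal L^0$ is smooth in $z$ with uniform bounds. The function $\varepsilon^2(\mathcal L^{\rm ex}-\mathcal L^0)$ is $O(\varepsilon)$ with its derivatives in $(z,\varepsilon w)$. The same holds after applying $|x|\nabla$ along $\mathcal C$. The third derivatives of $\sqrt{1+|q|^2}$ are $O(|q|)$, so
$$
\varepsilon^2|\mathcal L^0-\mathcal L^2|\le C\big(|x|\mu|z|^3+|z|^4\big), \tag{3.4}
$$
with the corresponding bounds on derivatives.

Let $I_p^{\rm ex}(w)$ be $\int_{\mathcal C}\mathcal L^{\rm ex}$ minus $\varepsilon^{-2}$ times the energy of the film $t=t_0$ over $B_R(p)$. Let $c_N$ be its Euclidean analogue at $w=0$. The constant $c_N$ does not depend on $p$.

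**Lemma 3.1.** *We have $|I_p^{\rm ex}(0)-c_N|\le CR^2+o(1)$ and*
$$
dI^{\rm ex}_p(0)[w]=\bar w-f(p)\int_Aw+o(1)\|w\| .
$$

**Proof.** On the core, the perturbation changes the value by $O(\delta^m/\varepsilon)=O(\delta)$ and the differential by $O(\delta^{m/2})\|w\|$.

On $A$ we use (2.2), (3.2) and (3.3). The terms $-\varepsilon ft+a$ change the value by at most $C\int|v_0|\le CR^2$. They add $-f(p)\int_Aw+O(\varepsilon\kappa^{-1/2})\|w\|$ to the differential. The term $b$ and the deviation of $g_0$ from the Euclidean metric change the value by at most $C\varepsilon\int|\nabla v_0|^2=o(1)$. Their contribution to the differential is at most
$$
C\varepsilon\|\nabla v_0\|_{L^2}\|w\|+C\int_A|x|^2\mu^2|w|=o(1)\|w\|,
$$
because $|x|^2\mu\to0$ in $L^2(A)$. ∎

### 3.3. The Jacobi operator about a neck

**Lemma 3.2.** *The form $Q$ is invertible on $\mathcal W_0$, with inverse bounded by $C$. Thus each $\psi$ has a unique extension $P\psi\in\mathcal W$ which is $Q$-orthogonal to $\mathcal W_0$. It satisfies $\|P\psi\|\le C_R\|\psi\|$ and*
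$$
Q(P\psi,P\psi')=\langle\psi,\psi'\rangle+o(1)\|\psi\|\,\|\psi'\|,\qquad \int_AP\psi-\int_{B_R}\hat\psi=o(1)\|\psi\| .
$$

**Proof.** Suppose that $w_N\in\mathcal W_0$, $\|w_N\|=1$ and $Q(w_N,\cdot)\to0$ on $\mathcal W_0$. A subsequence of $\delta^{(m-2)/2}w_N(\delta\,\cdot)$ converges weakly on $\mathcal C_*$. The limit defines a Jacobi field satisfying the assumptions of Lemma 2.2, by the Sobolev inequality if $m\ge3$. So it is zero. Hardy's inequality, with a logarithmic weight if $m=2$, controls the tails and gives $\int\mu^2w_N^2\to0$. By ellipticity $Q(w_N,w_N)\ge c-o(1)$, a contradiction. As $Q$ is symmetric, it is invertible.

The extension $P1$ is the dilation field, equal to $\zeta(|x|/\delta)/\zeta(R/\delta)$ on $A$. Differentiating the flux along dilations gives $Q(P1,w)=\kappa\bar w$ for all $w$. Direct computation gives $\|P1\|^2+\int_A|P1-1|\le C_R\kappa$.

If $\bar\psi=0$, then $\hat\psi(0)=0$ and $|\nabla\hat\psi|\le C_R\|\psi\|$ on $B_{R/2}$. Put $\tilde\psi=\big(1-\chi(|x|/(r_0\delta))\big)\hat\psi$, which vanishes on the core. Any $w\in\mathcal W$ extends from $A$ to $B_R$ with comparable Dirichlet energy, and
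$$
Q(\tilde\psi,w)=\int_{B_R}\nabla\hat\psi\cdot\nabla w+o(1)\|\psi\|\,\|w\| .
$$
The integral vanishes for $w\in\mathcal W_0$. So $\|P\psi-\tilde\psi\|=o(1)\|\psi\|$. The assertions follow by splitting a general $\psi$ into its mean and its part of mean zero. ∎

### 3.4. The energy of a neck

Define $w^f\in\mathcal W_0$ by $Q(w^f,w)=f(p)\int_Aw$ for all $w\in\mathcal W_0$. Then $\|w^f\|\le CR^{1+m/2}$. For $\varrho\ge r_0\delta$, let $\|\cdot\|_\varrho$ be the norm $\|\cdot\|$ computed on $\{|x|\le2\varrho\}$. We have
$$
\sup_\varrho\ \varepsilon\varrho^{-m/2}\|P\psi+w^f\|_\varrho=o(1)(1+\|\psi\|). \tag{3.5}
$$
For $m\ge3$ this holds because $\varepsilon\delta^{-m/2}\asymp\sqrt\kappa$. For $m=2$ it is clear when $\varrho/\delta\to\infty$. When $\varrho/\delta$ stays bounded, divide by $1+\|\psi\|$ and rescale by $\delta$. The rescaled functions converge in $H^1_{\rm loc}$ to a Jacobi field, which vanishes by Lemma 2.2.

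Choose $\eta=\eta(N)\to0$ such that $\eta^4$ dominates $\kappa$, $\varepsilon/\kappa$, $1/\log(1/\kappa)$, and the factors $o(1)$ in Lemma 3.1, Lemma 3.2 and (3.5). Set
$$
\mathcal L^{\rm in}=\mathcal L^2+\chi(|z|^2/\eta^2)\Big[\mathcal L^0-\mathcal L^2+\chi(\varepsilon w)(\mathcal L^{\rm ex}-\mathcal L^0)\Big].
$$
On $A$, let $\mathcal L^{\rm out}$ be obtained from $\mathcal L^{\rm ex}$ by the truncation of §3.1, applied to $v=v_0+w$. Using a fixed radial partition of unity, we pass from $\mathcal L^{\rm in}$ on $\{|x|\le R/2\}$ to $\mathcal L^{\rm out}$ near the rim. Let $I_p$ be defined like $I_p^{\rm ex}$, with this Lagrangian.

The functional $I_p$ is of class $C^1$ on $\mathcal W$. Its value and differential at $0$ are those of Lemma 3.1. By (3.1), (3.3) and (3.4), its second variation differs from $Q$ by at most $C_R(\eta+\varepsilon\eta^{-2}\kappa^{-1})$. Thus
$$
dI_p(w)=dI_p(0)+Q(w,\cdot)+\mathcal N(w),\qquad \mathcal N(0)=0,\qquad \operatorname{Lip}\mathcal N\le C_R\eta. \tag{3.6}
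$$
By Lemma 3.2 and the contraction principle, $I_p$ has a unique critical point $w_p(\psi)$ in $P\psi+\mathcal W_0$. It depends on $\psi$ with Lipschitz constant $C_R$. Define
$$
\Psi_p(\psi)=I_p(w_p(\psi)),\qquad \Psi^0_p(\psi)=\min\Big\{\int_{B_R(p)}L(x,v,\nabla v):v|_{\partial B_R(p)}=\psi\Big\}.
$$
The second problem is strictly convex by (3.1). The difference $\Psi_p-\Psi_p^0$ is the cost of inserting a neck into the film.

**Proposition 3.3.** *Let $\phi(s)=s+\frac\kappa2s^2$ and $e_p(\psi)=\Psi_p(\psi)-\Psi_p^0(\psi)-c_N-\phi(\bar\psi)$. Then*
$$
|e_p(0)|\le CR^2+o(1),\qquad \|de_p(0)\|+\operatorname{Lip}(de_p)\le C_R\eta .
$$
*Moreover, for all $\varrho\ge r_0\delta$,*
$$
\varepsilon\varrho^{-m/2}\|w_p(\psi)\|_\varrho\le C_R\,\eta^{3/2}(1+\|\psi\|). \tag{3.7}
$$

**Proof.** At $\psi=0$, both critical values differ from the values at the zero function by at most $CR^{m+2}+o(1)$. With Lemma 3.1 this proves the first estimate.

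Next, $d\Psi_p(\psi)[\psi']=dI_p(w_p(\psi))[P\psi']$. By (3.6) and Lemmas 3.1 and 3.2, this equals
$$
\bar\psi'+\kappa\bar\psi\bar\psi'+\int_{B_R}\nabla\hat\psi\cdot\nabla\hat\psi'-f(p)\int_{B_R}\hat\psi',
$$
up to an error whose norm at $\psi=0$ and whose Lipschitz constant are at most $C_R\eta$. By (3.1), the same computation for $\Psi_p^0$ gives the last two terms, with an error of the same kind. Subtracting proves the second estimate.

Finally, for $w=w_p(\psi)$ we have $\|w-P\psi-w^f\|\le C(\eta^4+\|\mathcal N(w)\|)$. If $m\ge3$, (3.7) already follows from $\varepsilon\delta^{-m/2}\le C_R\eta^2$. If $m=2$, then $\varepsilon\asymp\delta$ and $\big\||x|\mu\big\|_{L^4}\le C\sqrt\delta$. The cut-off restricts the remainder (3.4) to $|z|\le2\eta$. So its contribution to $\|\mathcal N(w)\|$ is at most
$$
C\varepsilon^{-1}\Big(\eta^{3/2}\big\||x|\mu\,|z|^{1/2}\big\|_{L^2}+\eta^2\|z\|_{L^2}\Big)\le C\eta^{3/2}(1+\|w\|).
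$$
The other terms contribute at most $C_R\eta^2\|w\|$. Together with (3.5), this gives (3.7). ∎

The last truncation is
$$
\tilde e_p(\psi)=e_p(0)+\chi(\|\psi\|^2/\Lambda^2)\,\big(e_p(\psi)-e_p(0)\big).
$$
If $R$ is small, then on all of $H^{1/2}(\partial B_R)$,
$$
|\tilde e_p|\le1,\qquad \|d\tilde e_p\|+\operatorname{Lip}(d\tilde e_p)=O(\eta). \tag{3.8}
$$

## 4. Adjusting the positions of the necks

### 4.1. The reduced energy

Let $\mathcal P$ be the compact set of configurations $\mathbf p=(p_1,\dots,p_N)$ in $K_\varepsilon$ with mutual distances at least $3R$. For $\mathbf p\in\mathcal P$ and $v\in H^1(K_\varepsilon)$, define
$$
\mathcal J(v;\mathbf p)=\int_{K_\varepsilon}L(x,v,\nabla v)+\sum_i\Big[\phi(\bar v(p_i))+\tilde e_{p_i}\big(v|_{\partial B_R(p_i)}\big)\Big],
$$
$$
\mathcal F(\mathbf p)=\inf_v\mathcal J(v;\mathbf p),\qquad \|v\|_{\mathbf p}^2=\int_{K_\varepsilon}|\nabla v|^2+\kappa\sum_i\bar v(p_i)^2 .
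$$
By (3.1) and (3.8),
$$
\Big|\mathcal J(v;\mathbf p)-\tfrac12\|v\|^2_{\mathbf p}+\int fv-\sum_i\bar v(p_i)\Big|\le CN. \tag{4.1}
$$

For small $R$ there is $\mathbf p^0\in\mathcal P$ which meets every ball of some radius $C$. To find it, take a maximal $C$-separated set, which has at most $N$ points if $C$ is large, and add points one at a time. The Poincaré inequality gives $\int v^2\le C_R\kappa^{-1}\|v\|^2_{\mathbf p^0}$. Hence (4.1) yields $\mathcal F(\mathbf p^0)\ge-C_RN/\kappa$.

The function $\mathcal F$ is upper semicontinuous, being an infimum over smooth $v$ of continuous functions. **From now on $\mathbf p$ is a maximum point of $\mathcal F$ on $\mathcal P$.**

**Lemma 4.1.** *For all $w\in H^1(K_\varepsilon)$,*
$$
\varepsilon^2\int w^2\le o(1)\|w\|_{\mathbf p}^2. \tag{4.2}
$$
*The functional $\mathcal J(\cdot\,;\mathbf p)$ has a unique minimizer $v$. It satisfies $\|v\|_{\mathbf p}^2\le C_RN/\kappa$ and*
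$$
\mathcal J(v+w;\mathbf p)\ge\mathcal F(\mathbf p)+\tfrac12(1-o(1))\|w\|_{\mathbf p}^2. \tag{4.3}
$$

**Proof.** We have $\mathcal J(\cdot\,;\mathbf p)\ge\mathcal F(\mathbf p^0)\ge-C_RN/\kappa$. Applying (4.1) to all multiples of $w$ gives
$$
\Big|\int fw-\sum_i\bar w(p_i)\Big|\le C_R\sqrt{N/\kappa}\,\|w\|_{\mathbf p}. \tag{4.4}
$$
The sum alone obeys the same bound, by the Cauchy–Schwarz inequality. The trace and Poincaré inequalities on the balls $B_R(p_i)$ give $\big\||w|\big\|_{\mathbf p}\le C_R\|w\|_{\mathbf p}$. Applying (4.4) to $|w|$, we obtain $\int|w|\le C_R\sqrt{N/\kappa}\,\|w\|_{\mathbf p}$.

By compactness of the embedding $H^1(K)\subset L^2(K)$ and scaling, for every $\theta>0$,
$$
\varepsilon^2\int w^2\le\theta\int|\nabla w|^2+C_\theta\frac{\varepsilon^2}N\Big(\int|w|\Big)^2\le\Big(\theta+C_\theta C_R\frac{\varepsilon^2}\kappa\Big)\|w\|^2_{\mathbf p}.
$$
This proves (4.2). By (3.1), (3.8) and (4.2), the differential of $\mathcal J(\cdot\,;\mathbf p)-\frac12\|\cdot\|^2_{\mathbf p}$ has Lipschitz constant $o(1)$. Existence, uniqueness and (4.3) follow. The bound on $v$ follows from $\mathcal J(v;\mathbf p)\le\mathcal J(0;\mathbf p)\le CN$, (4.1) and (4.4). ∎

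For this minimizer, set
$$
\tau(x)=1+\kappa\bar v(x),\qquad \tau_i=\tau(p_i),\qquad T=\max|\tau| .
$$
To leading order, $\tau_i$ is the flux through the $i$-th neck. The Euler–Lagrange equation, with (3.1) and (3.8), gives
$$
\int(\nabla v\cdot\nabla w-fw)+\sum_j\tau_j\bar w(p_j)=o(1)\|w\|_{H^1} \tag{4.5}
$$
for $w$ supported in a ball of bounded radius. Testing the equation with $w=1$ gives
$$
\sum_j\tau_j=N+O(\eta N\sqrt\kappa). \tag{4.6}
$$
In particular $T\ge1-o(1)$. The bound on $\|v\|_{\mathbf p}$ shows that
$$
|\tau_{i_0}|\le C_R\quad\text{for some }i_0. \tag{4.7}
$$

### 4.2. Moving one neck

Let $G(r)=\omega^{-1}\int_r^1s^{1-m}ds$ and $G_R(x)=G(\max\{|x|,R\})$. Then $-\Delta G_R$ is the uniform probability measure on $\partial B_R\subset\mathbb R^m$. Fix $\sigma=4^{-m}$, so that
$$
G(4R)-\sigma G(R)\to+\infty\quad\text{as }R\to0. \tag{4.8}
$$

We need the following inequality, valid for all $x,y\in K_\varepsilon$:
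$$
|\bar w(x)-\bar w(y)|^2\le\big[(2+\sigma)G(R)+C\log(2+d(x,y))\big]\int|\nabla w|^2. \tag{4.9}
$$
To prove it, let $Mw(x)$ be the mean of $w$ over the unit sphere about $x$. Radial integration and the Poincaré inequality at the scale $d(x,y)$ give
$$
|Mw(x)-Mw(y)|^2\le C\log(2+d(x,y))\int|\nabla w|^2 .
$$
In Euclidean space, $\bar w(x)-Mw(x)=\int\nabla w\cdot\nabla U_x$, where $U_x=G_R(\cdot-x)_+$. We have $\int|\nabla U_x|^2=G(R)$ and $\int\nabla U_x\cdot\nabla U_y\ge-MU_y(x)\ge-C$. Hence $\int|\nabla(U_x-U_y)|^2\le2G(R)+C$. The metric is almost Euclidean on bounded balls, so (4.9) follows from Young's inequality.

Averaging (4.9) over $y$, and using (2.3) and (4.2), we get
$$
\kappa\bar w(x)^2\le C_R\int|\nabla w|^2+o(1)\|w\|^2_{\mathbf p}.
$$
Put $\|w\|_i^2=\|w\|^2_{\mathbf p}-\kappa\bar w(p_i)^2$. It follows that
$$
\|w\|^2_{\mathbf p}\le C_R\|w\|_i^2,\qquad \Gamma:=\sup_{x,i,w}\frac{\bar w(x)^2}{\|w\|_i^2}\le\frac{C_R}\kappa. \tag{4.10}
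$$

Call a point $x$ *free* if $d(x,p_j)\ge3R$ for all $j$.

**Proposition 4.2 (exchange inequality).** *For every $i$, every free $x$ and every $\theta\in\mathbb R$,*
$$
\frac{2\theta\tau(x)-\theta^2-\tau_i^2}{2\kappa}\le2+\frac{1+o(1)}2\,\sup_w\frac{\big(\theta\bar w(x)-\tau_i\bar w(p_i)\big)^2}{\|w\|_i^2}. \tag{4.11}
$$
*For $\theta=\tau_i$, the left-hand side equals $\tau_i(\bar v(x)-\bar v(p_i))$.*

**Proof.** Let $\mathbf p'\in\mathcal P$ be obtained by moving $p_i$ to $x$. By (3.8), for any $v'=v+w$,
$$
\mathcal J(v';\mathbf p')\ge\mathcal J(v';\mathbf p)+\phi(\bar v'(x))-\phi(\bar v'(p_i))-2 .
$$
Apply (4.3) to the first term and the inequality $\phi(s)\ge\theta s-(\theta-1)^2/(2\kappa)$ to the second. Expand the third exactly. With (4.10) this gives
$$
\mathcal J(v';\mathbf p')\ge\mathcal F(\mathbf p)-2+\frac{2\theta\tau(x)-\theta^2-\tau_i^2}{2\kappa}+\theta\bar w(x)-\tau_i\bar w(p_i)+\frac{1-o(1)}2\|w\|_i^2 .
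$$
Take the infimum over $w$ and use $\mathcal F(\mathbf p')\le\mathcal F(\mathbf p)$. ∎

## 5. Analysis of the maximizing configuration

### 5.1. Local estimates

Let $\mathcal G(x)$ be the mean of $G_R$ over the Euclidean sphere $\partial B_R(x)$. This function is superharmonic. It satisfies $\mathcal G(0)=G(R)$, and $\mathcal G(x)=G(|x|)$ for $|x|\ge2R$.

**Lemma 5.1.** *In normal coordinates at any point $x_0$, there is a function $U$ with $-\Delta U=f(x_0)$ such that, on $B_8$,*
$$
v=U-\sum_{|p_j|<11}\tau_jG_R(\cdot-p_j)+o(T)\quad\text{in }H^1,
$$
$$
\bar v=U-\frac{R^2f(x_0)}{2m}-\sum_{|p_j|<11}\tau_j\,\mathcal G(\cdot-p_j)+o(T)\quad\text{uniformly}.
$$

**Proof.** Let $S=\sup_x\|v\|_{H^1(B_2(x))}$ and $v_1=v+\sum\tau_jG_R(\cdot-p_j)$. The sum has at most $C_R$ terms. By (4.5), the norm of $\Delta v_1+f(x_0)$ in $H^{-1}(B_{10})$ is at most $o(T)+C_R\varepsilon^2S$. Subtracting from $v_1$ the solution of the Dirichlet problem for this error defines $U$.

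Both formulas now hold with the error $o(T)+O(\varepsilon^2S)$. For the second one we use the trace inequality, the bound $|\nabla U|\le C_R(S+T)$ on $B_9$, and the fact that geodesic and Euclidean spheres differ by $O(\varepsilon^2)$.

Since $|\bar v|\le3T/\kappa$, the second formula bounds $|U|$ on $B_8$. Interior estimates and the first formula then give $S\le C_RT/\kappa+O(\varepsilon^2S)$. Therefore $\varepsilon^2S=o(T)$. ∎

Let $\operatorname{avg}$ denote the mean over the unit ball, and put $k(y)=\mathcal G(y)-\operatorname{avg}\mathcal G(\cdot-y)$. Then $0\le k\le C_R$, and $k=0$ for $|y|\ge2$. Moreover
$$
k\ge c\ \text{ on }B_{1/2},\qquad k(0)\ge G(R)-C,\qquad k(y)\ge G(|y|)-C\ \text{ for }2R\le|y|\le1. \tag{5.1}
$$
Lemma 5.1 yields the mean value formula
$$
\bar v(x_0)-\operatorname{avg}_{B_1(x_0)}\bar v=\frac{f(x_0)}{2(m+2)}-\sum_j\tau_jk(p_j)+o(T). \tag{5.2}
$$

**Lemma 5.2.** *Let $s=\pm1$ and $\alpha\ge0$. Suppose that $s(\bar v-\bar v(x_0))\le\alpha T$ on $B_8(x_0)$.*

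*(a) We have $\|\nabla v\|_{L^2(B_4(x_0))}+\sup_{B_4(x_0)}|\bar v-\bar v(x_0)|\le C_R(1+\alpha)T$.*

*(b) Suppose also that $s\tau(x_0)\ge T/2$, that $\alpha$ is independent of $N$ and $R$, and that $R$ is small in terms of $\alpha$. Then there is a free point $x\in B_{1/4}(x_0)$ with $s(\bar v(x_0)-\bar v(x))\le C(1+\alpha)T$.*

**Proof.** By Lemma 5.1, $s(U-U(0))\le(\alpha+C_R)T$ on $B_8$. Harnack's inequality gives (a).

For (b), part (a) shows that $s\tau_j\ge T/3$ whenever $p_j\in B_2(x_0)$. By (5.2),
$$
\sum_js\tau_jk(p_j)+\operatorname{avg}_{B_1(x_0)}\big[\alpha T+s(\bar v(x_0)-\bar v)\big]\le(\alpha+C)T .
$$
The summands and the integrand are nonnegative. So $B_{1/2}(x_0)$ contains at most $C(1+\alpha)$ of the points $p_j$. For small $R$, at least half of $B_{1/4}(x_0)$ is then free, and Chebyshev's inequality provides $x$. ∎

### 5.2. Separation and size of the necks

**Proposition 5.3.** *If $R$ is small enough, then for large $N$:*

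1. $\operatorname{osc}\bar v+\sup_x\|\nabla v\|_{L^2(B_4(x))}\le C_R\log(1/\kappa)$ *and* $\sqrt\kappa\,\max|\bar v|=o(1)$;
2. $d(p_i,p_j)>4R$ *for* $i\ne j$;
3. *the traces* $\psi_i=v|_{\partial B_R(p_i)}$ *satisfy* $\|\psi_i\|\le C_R$.

**Proof.** *Step 1: $T\le C_R$.* Let $|\tau(x_0)|=T$, and let $s$ be the sign of $\tau(x_0)$. Lemma 5.2(b), with $\alpha=0$, gives a free $x$ with $s\tau(x)\ge T/2$. Apply (4.11) with $\theta=s$ and $i=i_0$. By (4.7) and (4.10),
$$
T\le C_R+C_R\kappa\Gamma\le C_R .
$$

*Step 2: $\tau\ge1/C_R$.* Let $x_1$ be a minimum point of $\bar v$. By Lemma 5.2(a), $\tau_j=\tau(x_1)+o(1)$ whenever $p_j\in B_2(x_1)$. The left-hand side of (5.2) is nonpositive at $x_1$. So
$$
\tau(x_1)\sum_jk(p_j)\ge c .
$$
Hence $\tau(x_1)\ge1/C_R$, and some $p_j$ lies in $B_2(x_1)$. By Lemma 5.2(a) again,
$$
\min_j\bar v(p_j)\le\min\bar v+C_R. \tag{5.3}
$$

*Step 3: $\Gamma\le C_R\log(1/\kappa)$.* Suppose that a ball $B_\ell(x_0)$, with $2<\ell\le c/\varepsilon$, contains no $p_j$. By (5.2), $\bar v(x)\ge\operatorname{avg}_{B_1(x)}\bar v+c$ on $B_{\ell-2}(x_0)$. For a small constant $c'>0$, the minimum of $\bar v+c'd(\cdot,x_0)^2$ on $\overline{B_\ell(x_0)}$ is therefore attained outside $B_{\ell-2}(x_0)$. Thus
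$$
c'(\ell-2)^2\le\operatorname{osc}\bar v\le C_R/\kappa .
$$
So every ball of radius $C_R\kappa^{-1/2}$ contains some $p_j$. Consequently every ball of radius $C_R/\kappa$ contains at least $2/\kappa$ of them. Both radii are $o(1/\varepsilon)$.

Given $x$, $i$ and $w$, we can therefore find $j\ne i$ with $d(x,p_j)\le C_R/\kappa$ and $\bar w(p_j)^2\le\|w\|_i^2$. The claim follows from (4.9).

*Step 4: proof of 1.* By Lemma 5.2(b), there is a free $x$ with $\bar v(x)\ge\max\bar v-C_R$. Inequality (4.11) with $\theta=\tau_i$, together with Steps 1–3, gives $\bar v(x)-\bar v(p_i)\le C_R\log(1/\kappa)$ for every $i$. With (5.3), this bounds $\operatorname{osc}\bar v$. Lemma 5.2(a) then bounds $\nabla v$.

By (4.6), the average of the numbers $\bar v(p_j)$ is $O(\eta\kappa^{-1/2})$. This completes the proof of 1. In particular, $\tau\to1$ uniformly.

*Step 5: proof of 2 and 3.* Fix $i$. We use (4.11) with $\theta=\tau_i$ once more, now estimating the right-hand side by (4.9). For all free $x$,
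$$
\bar v(x)-\bar v(p_i)\le(1+\sigma)G(R)+C_0\big(1+d(x,p_i)\big),
$$
where $C_0$ is independent of $R$.

Let $x_0$ be a maximum point of $\bar v-C_0\,d(\cdot,p_i)$. Lemma 5.2(b) applies at $x_0$ with $\alpha=9C_0$, and gives a free point at which this maximum is attained up to a constant $C$. Consequently
$$
\bar v(y)-\bar v(p_i)\le(1+\sigma)G(R)+C+C_0\,d(y,p_i)\qquad\text{for all }y\in K_\varepsilon. \tag{5.4}
$$
Insert this in (5.2), centered at $p_i$. By (5.1), the term $j=i$ of the sum is at least $G(R)-C$. Hence
$$
\sum_{j\ne i}k(p_j)\le\sigma G(R)+C .
$$
If $d(p_i,p_j)\le4R$ for some $j\neq i$, then $G(4R)\le\sigma G(R)+C$. By (4.8) this is false for small $R$, which proves 2.

Finally, (5.4) and Lemma 5.2(a) give $\|\nabla v\|_{L^2(B_4(p_i))}\le C_R$. Together with 1, this proves 3. ∎

We now fix $R$ as in Proposition 5.3. We then take $\Lambda$ larger than the constant in 3. This is legitimate because that constant does not depend on $\Lambda$. Thus $\tilde e_{p_i}=e_{p_i}$ near $\psi_i$.

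## 6. Proof of Theorems 1.1 and 1.3

Let $w_i=w_{p_i}(\psi_i)$. Let $\Sigma$ consist of the graph of $t_0+\varepsilon v$ over $K_\varepsilon\setminus\bigcup B_R(p_i)$ and of the $N$ necks defined by the $w_i$.

Variations supported in $B_R(p_i)$ show that $v$ is the minimizer defining $\Psi^0_{p_i}(\psi_i)$ on that ball. The terms $\int_{B_R(p_i)}L$ and $-\Psi^0_{p_i}$ therefore cancel in $\mathcal J$, together with their first variations. So $(v,w_1,\dots,w_N)$ is a critical point of
$$
\int_{K_\varepsilon\setminus\bigcup B_R(p_i)}L(x,v,\nabla v)+\sum_iI_{p_i}(w_i) \tag{6.1}
$$
among functions with matching traces and $w_i\in\mathcal W$. The critical value is $\mathcal F(\mathbf p)+Nc_N$.

### 6.1. Removing the cut-offs

We use the classical gradient estimate for weak solutions of
$$
\operatorname{div}\mathbf A(y,u,\nabla u)=\mathbf B(y,u,\nabla u).
$$
Assume that $\mathbf A$ is $C^1$ and uniformly elliptic, with bounded derivatives in $(u,\nabla u)$. Assume also that $|\mathbf A|+|\mathbf A_y|+|\mathbf B|\le C(|u|+|\nabla u|+\beta)$. Then $u$ is locally $C^{1,\alpha}$, with norm at most $C(\|u\|_{H^1}+\beta)$. The same holds up to a smooth boundary, under a conormal condition whose data have $C^1$ norm at most $\beta$. See [13, Chapters 4 and 10] and [15].

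Consider first the points at distance at least $R/4$ from all the $p_i$. There $\Sigma$ is the graph of $t_0+\varepsilon\tilde v$, where $\tilde v=v$ outside the balls and $\tilde v=v_0+w_i$ inside them. The Lagrangian in (6.1) is the same on both sides of $\partial B_R(p_i)$. Apply the estimate to $\tilde v$ minus its local mean. By Proposition 5.3 and the inequality $\eta^{-2}\le\log(1/\kappa)$, we obtain
$$
|\nabla\tilde v|=O(\log(1/\kappa)),\qquad |\tilde v|=O(\kappa^{-1/2}).
$$
All the cut-offs are inactive in this region.

Next consider a point of the $i$-th neck with $\varrho=\max\{|x|,r_0\delta\}\le R/4$. We rescale by $\varrho$ and apply the estimate to $\varepsilon w_i/\varrho$, subtracting its local mean when we are away from the core. At the contact sphere, the constraint defining $\mathcal W$ produces conormal data which are spherical harmonics of degree one. Testing the equation with cut-off coordinate functions bounds these data by the right-hand side of the estimate. By (3.7),
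$$
|z|\le C\varepsilon\varrho^{-m/2}\|w_i\|_\varrho+C\varepsilon\eta^{-2}=o(\eta).
$$
Integrating inward from $|x|=R/4$ also gives $\varepsilon|w_i|=o(1)$.

Thus every cut-off is inactive, with room to spare, and (6.1) equals $\varepsilon^{-2}\mathcal E(\Sigma)$ up to a constant independent of $\mathbf p$. By (2.1) and elliptic regularity, $\Sigma$ is smooth up to the boundary and has constant mean curvature $\varepsilon H$. Parametrize its $i$-th boundary component by $\theta\in S^{m-1}$. For some $\beta_i\in\mathbb R^m$, we have there
$$
(\cos\gamma_\Sigma-\cos\gamma)\,\langle Z,n\rangle\,d\mathcal H^{m-1}=\langle\beta_i,\theta\rangle\,d\theta. \tag{6.2}
$$

### 6.2. The contact angle

Fix $i$ and a unit vector $e\in T_{p_i}K_\varepsilon$. Move $p_i$ to $p_i(s)=\exp_{p_i}(se)$. By Proposition 5.3, the new configuration $\mathbf p(s)$ lies in $\mathcal P$ for small $|s|$.

Choose a smooth family of diffeomorphisms $\Phi_s$ of $K_\varepsilon$, supported in $B_{2R}(p_i)$, with $\Phi_0=\mathrm{id}$. We require $\Phi_s$ to carry the normal coordinates of $B_R(p_i)$ to those of $B_R(p_i(s))$, the frames being related by parallel transport. Put
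$$
j(s,v')=\mathcal J(v'\circ\Phi_s^{-1};\mathbf p(s)).
$$

Here $N$ is fixed. The pulled-back Lagrangians depend smoothly on $s$. So the critical points on the necks move by $O(s)$, and $\partial_{v'}j(s,v)=O(s)$. The functional $j(s,\cdot)$ remains uniformly convex. Therefore
$$
\mathcal F(\mathbf p(s))=j(s,v)+O(s^2)=\varepsilon^{-2}\mathcal E\big((\Phi_s\times\mathrm{id})(\Sigma)\big)+\text{const}+O(s^2). \tag{6.3}
$$

Since $\mathbf p$ is a maximum point, the first variation of $\mathcal E$ along $Y=\partial_s\Phi_s|_{s=0}$ vanishes. On the $i$-th boundary component, $Y=e+o(1)$, $Z=-\theta$ and $n=-\theta+o(1)$. So (2.1) and (6.2) give
$$
\int_{S^{m-1}}\langle\beta_i,\theta\rangle\big(\langle e,\theta\rangle+o(1)\big)\,d\theta=0 .
$$
Taking $e$ parallel to $\beta_i$ shows that $\beta_i=0$. Hence $\gamma_\Sigma\equiv\gamma$.

### 6.3. End of the proof of Theorem 1.1

At the scale $\delta$, each core is $C^1$-close to a fixed piece of $\mathcal C_*$. It is therefore embedded, and it lies in $\{t>0\}$ except along its contact sphere. The rest of $\Sigma$ is the graph of a function $u$ over $K_\varepsilon\setminus\bigcup B_{r_0\delta}(p_i)$, and $u>0$ on the boundary of this set.

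At an interior minimum of $u$, the equation $\operatorname{div}F_q=F_t$ would give
$$
0\le F_t=-\varepsilon f+O(\varepsilon^2),
$$
contrary to (1.2). So $u>0$, and $\Sigma$ is properly embedded. By construction it is diffeomorphic to $K$ minus $N$ balls.

Scaling back gives a solution $\Sigma_N$ of (1.1) at Hausdorff distance $o(\varepsilon)$ from $K$. For any fixed large $\ell$, the parts of the necks with $|x|\le\ell\delta$ have total area tending to zero in the original metric. Elsewhere the slope is at most $C\ell^{1-m}+o(1)$. This proves the varifold convergence, and Proposition 2.1 gives (1.3). ∎

### 6.4. Prescribing the volume

Let $V_N$ be the volume of the film $\{0<t<t_0\}$ in the original metric. Then $V_N\to0$ and $V_{N+1}/V_N=1+O(1/N)$. Given a small $V$, choose $N$ with $V/V_N=1+O(1/N)$.

Keep $\varepsilon,\delta,t_0,\kappa$ unchanged, and replace $H$ by $H+\lambda$ in the energy, where
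$$
|\lambda|\le\lambda_0:=\sqrt{\eta\kappa}.
$$
The estimates of Section 3 are uniform for $H$ in a compact interval, so $\eta$ can be chosen independently of $\lambda$. The right-hand side of (4.6) gains the term $\lambda|K_\varepsilon|$, which is $o(N\sqrt\kappa)$. All the preceding arguments therefore remain valid.

Let $\mathcal F(\mathbf p,\lambda)$ be the corresponding reduced energy. Choose a maximum point $(\mathbf p,\lambda)$ of the upper semicontinuous function
$$
\mathcal F(\mathbf p,\lambda)+\lambda\,\varepsilon^{-m-2}(V-V_N)\qquad\text{on }\mathcal P\times[-\lambda_0,\lambda_0].
$$
Then $\mathbf p$ maximizes $\mathcal F(\cdot,\lambda)$. So it yields a solution of (1.1) with mean curvature $H+\lambda$, which bounds a set $E$. By the argument leading to (6.3), the derivative of the maximized function with respect to $\lambda$ is
$$
\varepsilon^{-m-2}\big(V-\operatorname{Vol}(E)\big),
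$$
where the volume is taken in the original metric.

Suppose that $\lambda=\pm\lambda_0$. The modified (4.6) and Proposition 5.3 give $\pm\bar v\asymp\sqrt{\eta/\kappa}$ uniformly. Outside the balls, $v$ differs from $\bar v$ by $O(\log(1/\kappa))$. On each neck, Lemma 3.2 gives $\int_Aw_i=\int_{B_R}\hat\psi_i+O(1)$, and the core has negligible volume. Since $t_0\asymp\varepsilon/\kappa$, it follows that
$$
\pm\big(\operatorname{Vol}(E)/V_N-1\big)\asymp\sqrt{\eta\kappa}\gg1/N .
$$
The derivative is then negative at $\lambda_0$ and positive at $-\lambda_0$, which contradicts maximality. So $|\lambda|<\lambda_0$, the derivative vanishes, and $\operatorname{Vol}(E)=V$. This proves Theorem 1.3, with $H_V=H+\lambda$. ∎
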